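\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{exs}[theorem]{Examples}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Rpt}{\mathbb R_+^\times}
\newcommand{\cD}{\mathcal D}
\newcommand{\fn}{\mathfrak n}
\newcommand{\bX}{\mathbf X}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Maximal hypoellipticity up to a characteristic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for H\"ormander vector fields of step two, the solution of the Dirichlet problem with $L^2$ data has all its second horizontal derivatives in $L^2$. This holds on every smooth bounded domain, whatever its characteristic set. It holds for sub-Laplacians and for Hermitian systems, and it fails in step three. We deduce it from an abstract theorem which reduces weighted estimates at characteristic points to the absence of certain homogeneous solutions on a cone.

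The proof adapts Mohsen's use of $C^*$-algebras of Type I.
\end{abstract}
\tableofcontents

\section*{Introduction}
Let $\Omega\subseteq\R^n$ be a bounded domain with smooth boundary, and $X_1,\dots,X_m$ smooth real vector fields which satisfy H\"ormander's condition near $\overline\Omega$. Let $V$ be the completion of $C_c^\infty(\Omega)$ for the norm $\norm u_{L^2}+\sum\norm{X_iu}_{L^2}$. A boundary point is \emph{characteristic} if all the $X_i$ are tangent to $\partial\Omega$ there. We denote the set of such points by $\Sigma$.
If the $X_i$ span $\R^n$, then $\Sigma$ is empty and the Dirichlet problem with $L^2$ data has its solution in $H^2(\Omega)$. In general, the following is known.

\begin{theorem}[\cite{RS,KN,Der,Jer1,Jer2}]\label{known}
Let $u\in V$ satisfy $\sum X_i^*X_iu=f\in L^2(\Omega)$.
\begin{enumerate}
\item The derivatives $X_iX_ju$ belong to $L^2_{\mathrm{loc}}(\Omega)$.
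\item If $f\in C^\infty(\overline\Omega)$, then $u\in C^\infty(\overline\Omega\setminus\Sigma)$.
\item There are a domain in the Heisenberg group and $f\in C^\infty(\overline\Omega)$ for which the $X_iu$ are not all bounded near $\Sigma$.
\end{enumerate}
\end{theorem}

Characteristic points cannot be avoided: in the first Heisenberg group, every boundary which is diffeomorphic to a sphere has one. The third statement, due to Jerison, rules out Schauder estimates at these points. It leaves open whether the first statement holds up to the boundary, that is, whether the Dirichlet problem has strong solutions. Bramanti and Toschi \cite{BT} record that second order Sobolev estimates up to the boundary are unknown.

The closest earlier work is \cite{Jer2}, where Jerison treats strongly isolated characteristic points in the Heisenberg group by the Mellin transform. Abedin and Tralli \cite{AT} prove pointwise estimates at characteristic points in that group, under geometric hypotheses on the domain. The boundary regularity results in Street's recent theory of maximally subelliptic boundary value problems \cite{St1,St2,St3} concern $\partial\Omega\setminus\Sigma$.

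In this article we answer the question in $L^2$. The answer is positive in step two and negative in step three. We allow systems
\[
L=\sum_{i,j}X_i^*A_{ij}X_j,\qquad A_{ij}\in C^\infty(\overline\Omega,M_d(\C)),
\]
such that for some $\lambda>0$,
\begin{equation}\label{leg}
\Re\sum_{i,j}\langle\xi_i,A_{ij}\xi_j\rangle\ge\lambda\sum_i|\xi_i|^2,\qquad\forall\,\xi_1,\dots,\xi_m\in\C^d.
\end{equation}
We call $L$ \emph{Hermitian} if $A_{ij}^*=A_{ji}$. The vector fields have \emph{step two} if the $X_i$ and the $[X_i,X_j]$ span $\R^n$ at each point of $\overline\Omega$. No constant rank condition is imposed.

\begin{theorem}\label{main}
Suppose that the vector fields have step two and that $L$ is Hermitian. For every $f\in L^2(\Omega)$, the solution $u\in V$ of $Lu=f$ satisfies
\[
\norm u_{H^1(\Omega)}+\sum_{i,j}\norm{X_iX_ju}_{L^2(\Omega)}\le C\norm f_{L^2(\Omega)}.
\]
\end{theorem}

To our knowledge this is new even for the sub-Laplacian of the Heisenberg group. It also covers the Kohn Laplacian on $(0,q)$-forms of $\mathbb H^k$, $0<q<k$, and it implies estimates for non-divergence operators with continuous coefficients (Corollary \ref{nondiv}). Proposition \ref{three} gives the counterexample in step three.

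Theorem \ref{main} is a case of a weighted estimate. Write $\Omega=\{\varphi>0\}$ with $d\varphi\ne0$ on $\partial\Omega$, and let
\[
\rho=\Big(\varphi+\sum_j(X_j\varphi)^2\Big)^{1/2},\qquad H_{ij}(x)=X_iX_j\varphi(x).
\]
The function $\rho$ vanishes exactly on $\Sigma$. For $x\in\Sigma$, the matrices $H(x)$ and $A(x)$ define a Dirichlet problem on a cone. Its homogeneous solutions define the \emph{critical weights} at $x$, see Definition \ref{crit}.

\begin{theorem}\label{weighted}
Suppose that the vector fields have step two, and that no $\theta\in(0,\theta_0]$ is critical at any point of $\Sigma$. If $0\le\theta\le\theta_0$ and $\rho^{1-\theta}f\in L^2$, then the solution $u\in V$ of $Lu=f$ satisfies
\[
\sum_{i,j}\norm{\rho^{1-\theta}X_iX_ju}_{L^2}+\sum_i\norm{\rho^{-\theta}X_iu}_{L^2}+\norm{\rho^{-1-\theta}u}_{L^2}\le C\norm{\rho^{1-\theta}f}_{L^2}.
\]
\end{theorem}

Let us explain where $C^*$-algebras enter. The set $\Sigma$ need not be a manifold, so there is no polar coordinate system in which to take a Mellin transform. Instead we rescale $\Omega$ along sequences which approach $\Sigma$. Each limit is a unitary representation of a nilpotent Lie group $N$, whose Lie algebra contains the defining function as well as the vector fields. We need an estimate which is uniform over all these representations, while the hypothesis concerns only one of them, the cone.

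We bridge this gap with the idea of Mohsen's proof of the Rockland conjecture \cite{Moh}. For a $C^*$-algebra of Type I, invertibility can only fail in a representation where the operator is already Fredholm. In such a representation, the constancy of the index along a family of conjugates moves the question to a space where injectivity is known. In \cite{Moh}, one conjugates by order reducing operators and reaches the smooth vectors. Here we conjugate by powers of $\rho$ and reach the energy space, where \eqref{leg} gives injectivity. Only the representation fixed by the dilations escapes this argument, and it is the cone.

The other ingredients also have precedents. Conditions on homogeneous solutions go back to Kondrat'ev \cite{Kon}, and our localization is that of the theory of limit operators \cite{RRS}. To exclude critical weights in $(0,1]$ we use one-sided translations as in Savar\'e \cite{Sav}. The conclusion is analogous to a theorem of Kozlov and Maz'ya on Lipschitz cones, see \cite{KMR}.

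\section{Abstract Dirichlet problems and weighted estimates}\label{sec1}
Our conventions are as follows.
\begin{itemize}
\item Inner products are linear in the second variable, and $V'$ is the anti-dual of $V$.
\item Functions and vectors have $d$ components. A norm without subscript is the $L^2$ norm or the norm of the representation space. We write $\norm{Xu}^2=\sum\norm{X_iu}^2$, and similarly for $XXu$.
\item An operator is \emph{left Fredholm} if it has closed range and finite dimensional kernel, or equivalently if it is bounded below modulo a compact operator. The index, which may be $-\infty$, is constant along norm continuous paths of such operators \cite[Theorem IV.5.17]{Kato}.
\end{itemize}
We also use the subelliptic estimate of step two. If the $X_i$ and $[X_i,X_j]$ span $\R^n$ on a compact set $K$, then
\begin{equation}\label{sub}
\norm u_{H^{1/2}}\le C(\norm{Xu}+\norm u),\qquad \operatorname{supp}u\subseteq K.
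\end{equation}
Indeed, $\norm u_{H^{1/2}}^2$ is bounded by a sum of terms $\norm u^2$, $|\langle Pu,X_iu\rangle|$ and $|\langle Pu,[X_i,X_j]u\rangle|$ with $P$ of order $0$, and one integrates the last ones by parts. The constant is locally uniform in the vector fields.

Throughout this section, $H$ is a fixed real $m\times m$ matrix which is \emph{not symmetric}, and the $A_{ij}$ are constant matrices satisfying \eqref{leg}.

\paragraph{The group:}
Let $\fn$ be the nilpotent Lie algebra with basis $X_i$, $X_{ij}$ $(i<j)$, $\tau$, $\alpha_j$, $z$ and non-zero brackets
\[
[X_i,X_j]=X_{ij},\quad[X_i,\tau]=\alpha_i,\quad[X_i,\alpha_j]=H_{ij}z,\quad[X_{ij},\tau]=(H_{ij}-H_{ji})z.
\]
Let $N$ be its simply connected group. The dilation $\delta_r$ is the automorphism which multiplies $X_i,X_{ij},\tau,\alpha_j,z$ by $r,r^2,r^{-2},r^{-1},1$ respectively. A \emph{model} is a unitary representation of $N$ in which $z$ acts by $\sqrt{-1}$. The irreducible models form a closed subset $Z$ of $\widehat N$.

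By the theorems of Kirillov and Brown \cite{Kir,Bro}, $\widehat N$ is homeomorphic to $\fn^*/N$, and $C^*(N)$ acts by compact operators in each irreducible representation. In particular, $C^*(N)$ is of Type I.

\begin{prop}\label{orbits}
The orbits of the dilations in $Z$ are locally closed. There is at most one fixed point. For every other $\pi\in Z$, the map $r\mapsto\pi\circ\delta_r$ is a homeomorphism from $\Rpt$ onto the orbit of $\pi$.
\end{prop}
\begin{proof}
The group $N\rtimes\Rpt$ is the identity component of a real algebraic group which acts algebraically on $\fn^*$. So its orbits are locally closed, each is homeomorphic to the quotient by a stabilizer, and stabilizers have finitely many components. The image in $\Rpt$ of the stabilizer of $\ell\in\fn^*$ is therefore trivial or everything.

In the second case, $\ell$ is annihilated by $D+W$, where $D$ generates the dilations and $W\in\fn$. Since $D$ is invertible on $\fn/\R z$, induction along the lower central series shows that $D+W$ is $N$-conjugate to an element of $D+\R z$. So the $N$-orbit of $\ell$ contains a dilation invariant functional. Such a functional is determined by its value on $z$.
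\end{proof}

\paragraph{The Dirichlet problem in a model:}
In a model $\pi$, the elements $\tau$ and $\alpha_j$ act by $\sqrt{-1}\,t$ and $\sqrt{-1}\,a_j$, where $t,a_1,\dots,a_m$ are commuting self-adjoint operators. They play the role of $\varphi$ and $X_j\varphi$. The \emph{support} of a vector is its spectral support in $\R^{1+m}$. Functions $h$ of $(t,a)$ act as operators, and
\[
[X_i,h]=\bX_ih,\qquad\text{where }\ \bX_i=a_i\partial_t+\sum_jH_{ij}\partial_{a_j}.
\]
Let $\cD$ be the space of smooth vectors whose support is a compact subset of $\{t>0\}$. On $\{t\ge0\}$ we put $\rho=(t+|a|^2)^{1/2}$. The functions $\bX_i\rho$ are bounded.

Choose $i,j$ with $\kappa:=H_{ij}-H_{ji}\ne0$. Then $[\bX_i,\bX_j]=\kappa\partial_t$, so
\[
\kappa\rho^{-2}=\bX_i(\bX_j\log\rho^2)-\bX_j(\bX_i\log\rho^2).
\]
For real $h$ and $u\in\cD$, one has $\langle u,(\bX_ih)u\rangle=-2\Re\langle X_iu,hu\rangle$. Hence $\norm{u/\rho}^2\le C\norm{Xu}\norm{u/\rho}$, which gives the Hardy inequality
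\begin{equation}\label{hardy}
\norm{u/\rho}\le C\norm{Xu}.
\end{equation}
Let $V$ be the completion of $\cD$ for $\norm u_V=\norm{Xu}$, and $q(u,v)=\sum\langle X_iv,A_{ij}X_ju\rangle$.

A \emph{weight} is a smooth positive function $w$ of $\rho$ such that $\beta_i:=\bX_i\log w$ is $O(1/\rho)$. By \eqref{hardy}, bounded weights act boundedly on $V$, and the form
\[
q_w(u,v):=q(wu,w^{-1}v)=\sum_{i,j}\langle(X_i-\beta_i)v,A_{ij}(X_j+\beta_j)u\rangle
\]
defines a bounded operator $L_w:V\to V'$. When $w=\rho^\theta$ we write $q_\theta$ and $L_\theta$. By \eqref{leg}, the operator $L_0$ is invertible and
\begin{equation}\label{garding}
\norm u_V\le C(\norm{L_wu}_{V'}+\norm{u/\rho}).
\end{equation}
For a real cutoff function $\chi$, omitting the sum over $i,j$, one has
\begin{equation}\label{comm}
q_w(\chi u,v)-q_w(u,\chi v)=\langle(X_i-\beta_i)v,A_{ij}(\bX_j\chi)u\rangle-\langle(\bX_i\chi)v,A_{ij}(X_j+\beta_j)u\rangle .
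\end{equation}
From now on $\theta\in[0,\theta_0]$. The constants do not depend on $\theta$ or on the model.

\begin{prop}\label{loc}
Let $R\ge1$ and $0\ne u\in\cD$ with $\norm{L_\theta u}_{V'}\le R^{-1}\norm{u/\rho}$. Let $(\chi_\iota)$ be smooth real functions whose supports overlap at most $C_0$ times, with $|\chi_\iota|\le1$, $|\bX\chi_\iota|\le C_0/(R\rho)$, and $\sum\chi_\iota^2=1$ on the support of $u$. Then for some $\iota$, the vector $v=\chi_\iota u$ is non-zero and
\[
\norm{L_\theta v}_{V'}\le CR^{-1}\norm{v/\rho},
\]
where $C$ is independent of $R$ and $u$.
\end{prop}
\begin{proof}
If $v_\iota\in V$, then $\norm{\sum\chi_\iota v_\iota}_V^2\le C\sum\norm{v_\iota}_V^2$ by \eqref{hardy}. Summing \eqref{comm} over $\iota$ and using duality, we get
\[
\sum\norm{L_\theta(\chi_\iota u)}_{V'}^2\le C\norm{L_\theta u}_{V'}^2+CR^{-2}\norm u_V^2.
\]
By \eqref{garding}, the right side is at most $CR^{-2}\norm{u/\rho}^2=CR^{-2}\sum\norm{\chi_\iota u/\rho}^2$.
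\end{proof}

\begin{prop}\label{member}
A vector $u$ which lies in the domain of every $X_i$, and whose support is a compact subset of $\{t\ge0\}$, belongs to $V$.
\end{prop}
\begin{proof}
The flows of the $X_{ij}$ commute with the $X_k$ and the $a_k$, and translate $t$. At least one of them translates $t$ non-trivially. By averaging over these flows, we approximate $u$ and $Xu$ and reduce to the case where $u$ has compact support in $\{t>0\}$ and lies in the domain of every $X_{ij}$. Then $u$ is a $C^1$ vector of $\pi$. If $f_k\in C_c^\infty(N)$ is an approximate identity, then $\pi(f_k)u\in\cD$ for large $k$, and $\pi(f_k)u\to u$ in the $C^1$ norm.
\end{proof}

\paragraph{The cone:}
Let $E\subseteq\R^m$ be the span of the rows of $H$. Put
\[
Y=\R\times E,\qquad Y_+=Y\cap\{t>0\},\qquad Q=\dim E+2.
\]
The $\bX_i$ are tangent to $Y$, divergence free, and of step two on $Y$. With multiplication by $t$ and $a_j$, they define a model $\pi_0$ on $L^2(Y)$. It is irreducible because their flows act transitively. It is invariant under dilations, which act on $Y$ by $\delta_r(t,a)=(r^2t,ra)$. So it is the fixed point in Proposition \ref{orbits}.

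\begin{dfn}\label{crit}
A real number $\theta$ is a \emph{critical weight} if there is a non-zero function $u$ on $Y_+$ such that
\begin{enumerate}
\item $\chi u\in V$ for every $\chi\in C_c^\infty(Y\setminus\{0\})$,
\item $\sum\bX_iA_{ij}\bX_ju=0$ on $Y_+$,
\item $u\circ\delta_r=r^su$ for all $r>0$, where $s\in\C$ and $\Re s=1+\theta-Q/2$.
\end{enumerate}
\end{dfn}

We can now state the abstract theorem.

\begin{theorem}\label{abstract}
Suppose that no $\theta\in(0,\theta_0]$ is critical. Then there is $c>0$ such that in every model, and for every $\theta\in[0,\theta_0]$,
\[
\norm{L_\theta u}_{V'}\ge c\norm u_V,\qquad\forall u\in V.
\]
\end{theorem}

\begin{exs}
\begin{enumerate}
\item A paraboloid $\{t>M|z|^2\}$ in the first Heisenberg group gives a matrix $H$ of rank two. Then $Q=4$, and $Y_+$ is the paraboloid itself. This is the situation of \cite{Jer2}.
\item If $H$ has rank one, then $Q=3$, and the problem on the cone is a problem of Grushin type in a plane. This occurs along curves of characteristic points. A frequency along the curve gives an irreducible model other than $\pi_0$.
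\end{enumerate}
\end{exs}

\begin{proof}[Proof of Theorem \ref{abstract}]
For a model $\pi$, let $c(\pi)$ be the infimum of $\norm{L_\theta u}_{V'}/\norm{u/\rho}$ over $0\ne u\in V$ and $\theta\in[0,\theta_0]$. It is invariant under dilations. For $F\subseteq Z$, let $c(F)=\inf_{\pi\in F}c(\pi)$, with $c(\emptyset)=+\infty$. Since $L_\theta$ is norm continuous in $\theta$, \eqref{garding} shows that $c(\pi)>0$ if and only if each $L_\theta$ is bounded below.

For $F$ closed, let $I_F$ be the ideal of elements of $C^*(N)$ which vanish in every $\pi\in F$.

\begin{lem}\label{integral}
If a model $\pi$ vanishes on $I_F$, then $c(\pi)\ge c(F)$.
\end{lem}
\begin{proof}
Since $\pi$ is a direct sum of separable models, we can suppose that it is separable. It is then a direct integral of elements of $F$ \cite[Chapter 8]{Dix}. In any model, the vectors $h\pi(f)\xi$, with $h\in C_c^\infty(\{t>0\})$ and $f\in C_c^\infty(N)$, span a dense subspace of $V$, and countably many $h$ and $f$ suffice. So $V$, $V'$ and $L_\theta$ are the direct integrals of the corresponding objects.
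\end{proof}

By this lemma and \eqref{garding}, it is enough to prove that $c(Z)>0$.

\begin{lem}\label{limit}
Let $F\subseteq Z$ be closed. Let $\pi_n$ be models, $\theta_n\in[0,\theta_0]$, and $0\neq u_n\in\cD(\pi_n)$ with $\norm{L_{\theta_n}u_n}_{V'}=o(\norm{u_n/\rho})$. Suppose that
\[
\norm{(\pi_n\circ\delta_{r_n})(f)}\to0,\qquad\forall f\in I_F,
\]
whenever each $r_n$ is a value of $\rho$ on the support of $u_n$. Then $c(F)=0$.
\end{lem}
\begin{proof}
Fix $R\ge1$, and $\chi\in C_c^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\chi(s-j)^2=1$. For $n$ large, apply Proposition \ref{loc} to the functions $\chi(R^{-1}\log\rho-j)$. Let $r_n$ be a value of $\rho$ on the support of the resulting vector, and replace $\pi_n$ by $\pi_n\circ\delta_{r_n}$. We obtain $v_n\in\cD(\pi_n)$, supported in the compact set $K=\{t\ge0,\ e^{-2R}\le\rho\le e^{2R}\}$, with
\[
\norm{v_n/\rho}=1,\qquad\norm{L_{\theta_n}v_n}_{V'}\le C/R .
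\]
By \eqref{garding}, $\norm{Xv_n}$ is bounded.

Fix a free ultrafilter, along which the limits below are taken, and let $\theta=\lim\theta_n$. Consider the bounded sequences $(\xi_n)$ such that $\sup_n\norm{\pi_n(g)\xi_n-\xi_n}\to0$ as $g\to e$. Their Hausdorff completion for the semi-norm $\lim\norm{\xi_n}$ carries a model $\pi$. Elements of $C_c(N)$, and functions $h\in C_c^\infty(\R^{1+m})$, act term by term. In particular $\pi$ vanishes on $I_F$.

The elements $X_i,\tau,\alpha_j,z$ generate $\fn$, and their images of $v_n$ are bounded. So $(v_n)$ defines a vector $v$ of $\pi$. It is supported in $K$, and $\norm{v/\rho}=1$. It lies in the domain of $X_i$, because $\norm{\pi(e^{sX_i})v-v}=O(|s|)$. By Proposition \ref{member}, $v\in V$.

Let $\psi$ be a finite sum of vectors $h\pi(f)\xi$ as in Lemma \ref{integral}, with $\xi=(\xi_n)$. It is represented by a sequence $\psi_n\in\cD(\pi_n)$, and all its derivatives are represented by those of $\psi_n$. Moving the derivatives onto $\psi$, we get
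\[
|q_\theta(v,\psi)|=\lim|q_{\theta_n}(v_n,\psi_n)|\le CR^{-1}\norm\psi_V .
\]
Hence $c(F)\le c(\pi)\le C/R$, and $R$ is arbitrary.
\end{proof}

\begin{lem}\label{cone}
One has $c(\pi_0)>0$.
\end{lem}
\begin{proof}
The operator $Uu=2^{(Q-2)/2}u\circ\delta_2$ preserves $\norm{Xu}$, $\norm{u/\rho}$ and $q_\theta$. The Floquet transform $u\mapsto\sum_k\zeta^{-k}U^ku$ decomposes $V$ and $L_\theta$ as direct integrals over $|\zeta|=1$. The fibre $V_\zeta$ consists of the functions which satisfy the first condition of Definition \ref{crit} and $Uu=\zeta u$. Its norms are taken over $\{1\le\rho<2\}$. The inequality \eqref{garding} holds in each fibre.

Suppose that $L_\theta$ is not bounded below. Then $\theta>0$, and there are $u_n\in V_{\zeta_n}$ with $\norm{u_n/\rho}=1$ and $\norm{L_\theta u_n}_{V_{\zeta_n}'}\to0$. By \eqref{garding} and \eqref{sub}, a subsequence converges locally in $L^2$ to a non-zero $u\in V_\zeta$ with $L_\theta u=0$. The same two inequalities show that the space of these solutions is finite dimensional. The dilations act on it, so they have a common eigenvector $u_0$. The function $\rho^\theta u_0$ shows that $\theta$ is critical, which is excluded.
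\end{proof}

The next lemma is the counterpart of the index argument of \cite{Moh}.

\begin{lem}\label{index}
Let $\pi\in Z\setminus\{\pi_0\}$, and let $O$ be its orbit. If $c(\overline O\setminus O)>0$, then $c(\pi)>0$.
\end{lem}
\begin{proof}
The set $F=\overline O\setminus O$ is closed by Proposition \ref{orbits}. The algebra $I_F/I_{\overline O}$ has spectrum $O\simeq\Rpt$. So for $f\in I_F$, the norm of $(\pi\circ\delta_r)(f)$ tends to $0$ as $r\to0$ and as $r\to\infty$ \cite[3.3.7]{Dix}. By Lemma \ref{limit} and \eqref{garding}, there is $r_0\in(0,1/2)$ such that
\begin{equation}\label{ends}
\norm u_V\le C\norm{L_\theta u}_{V'}
\end{equation}
for all $\theta\in[0,\theta_0]$ and all $u\in\cD$ supported in $\{\rho\le r_0\}$ or in $\{\rho\ge1/r_0\}$.

If $\chi\in C_c^\infty(0,\infty)$, then $u\mapsto\chi(\rho)u$ is compact from $V$ to the representation space. Indeed, the image of the unit ball is bounded, and $N$ acts equicontinuously on it. So $\pi(f_k)$ tends to the identity uniformly on this image, where $f_k$ is an approximate identity. The operators $\pi(f_k)$ are compact.

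Let $\omega$ be a weight equal to $\rho$ for $\rho\le1/2$ and to $1$ for $\rho\ge2$. For $\theta,\theta'\in[0,\theta_0]$, let $L_{\theta,\theta'}$ be the operator associated with the weight $\omega^\theta(\rho/\omega)^{\theta'}$. It coincides with $L_\theta$ for small $\rho$ and with $L_{\theta'}$ for large $\rho$. Take a partition of unity in $\rho$ with three terms. Apply \eqref{ends} to the two outer terms and \eqref{garding} to the middle one. The commutators \eqref{comm} are compact. So $L_{\theta,\theta'}$ is left Fredholm. Since $L_{0,0}=L_0$ is invertible, every $L_{\theta,\theta'}$ has index $0$.

Suppose that $L_{\theta,0}u=0$. As $\omega^\theta$ is bounded, $\omega^\theta u\in V$, and $L_0(\omega^\theta u)=0$. So $u=0$. Having index $0$, the operator $L_{\theta,0}$ is invertible.

The bounded weight $\eta=(\rho/\omega)^{-\theta}$ is injective on $V$, so its transpose $\eta'$ has dense range in $V'$. Moreover $L_{\theta,\theta}\,\eta=\eta'L_{\theta,0}$. Therefore $L_\theta=L_{\theta,\theta}$ has dense range. It is Fredholm of index $0$, hence invertible.
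\end{proof}

Suppose now that $c(Z)=0$, and consider the closed dilation invariant sets $F\subseteq Z$ with $c(F)=0$. This family is stable under intersections of chains. Indeed, $Z$ is second countable, so it is enough to consider a decreasing sequence $F_n$, with intersection $F$. The union of the $I_{F_n}$ is dense in $I_F$. So Lemma \ref{limit} applies to any $\pi_n\in F_n$ with $c(\pi_n)\to0$, and gives $c(F)=0$.

By Zorn's lemma, the family has a minimal element $F$. It is not the union of two proper closed invariant subsets. So each non-empty invariant open subset of $F$ is dense. As $F$ is a second countable Baire space \cite[3.4.13]{Dix}, it contains a point $\pi$ whose orbit $O$ is dense. By Proposition \ref{orbits} and minimality, $c(F\setminus O)>0$. By Lemma \ref{cone} or Lemma \ref{index}, $c(O)=c(\pi)>0$. So $c(F)>0$, a contradiction.
\end{proof}

\begin{ques}
We will see that no $\theta\in(0,1]$ is critical if $A_{ij}^*=A_{ji}$. Which other coefficients have this property?
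\end{ques}

\section{The Dirichlet problem in step two}\label{sec2}
We return to $\Omega$. Until the last paragraph, the vector fields have step two. The material up to Proposition \ref{nonchar} uses standard methods \cite{FP,KN}. We give the proofs because we need systems and uniform constants.

\paragraph{The energy space:}
By \eqref{sub}, the inclusion $V\subseteq L^2$ is compact. If $u\in V$ and $Xu=0$, then the extension of $u$ by zero has zero gradient, so $u=0$. Hence we can take $\norm u_V=\norm{Xu}$.

Let $x_0\in\Sigma$. Some bracket is transverse to $\partial\Omega$ at $x_0$, so $H(x_0)$ is not symmetric. The critical weights at $x_0$ are by definition those of $H(x_0)$ and $A(x_0)$. One has
\[
|X\rho|\le C,\qquad[X_i,X_j]\rho^2=H_{ij}-H_{ji}+O(\rho).
\]
So the proof of \eqref{hardy} applies to functions supported near $x_0$, with an additional term $C\norm u$. By a partition of unity, \eqref{hardy} holds on $V$. We define $q_\theta$ and $L_\theta$ as in Section \ref{sec1}. Then \eqref{garding}, \eqref{comm} and Proposition \ref{loc} hold with the same proofs, with $\cD=C_c^\infty(\Omega)$.

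\paragraph{Rescaling:}
For $x\in\overline\Omega$ and $0<r\le1$, let $M_{x,r}$ be the positive symmetric matrix such that
\[
|M_{x,r}\xi|^2=r^2\sum_i\langle X_i(x),\xi\rangle^2+r^4|\xi|^2 .
\]
Then $\norm{M_{x,r}}\le Cr$ and $\norm{M_{x,r}^{-1}}\le r^{-2}$. If $|x-x'|=O(r)$ and $r'$ is comparable to $r$, then $|M_{x',r'}\xi|$ is comparable to $|M_{x,r}\xi|$. We call the image of the unit ball under the chart $y\mapsto x+M_{x,r}y$ an \emph{ellipsoid of scale} $r$. In this chart, $rX_i$ becomes
\[
\tilde X_i(y)=rM_{x,r}^{-1}X_i(x+M_{x,r}y).
\]
The following properties hold uniformly in $x$ and $r$, for bounded $y$ such that $x+M_{x,r}y$ stays near $\overline\Omega$.
\begin{enumerate}
\item The $\tilde X_i$ are bounded, and their derivatives of order $k\ge1$ are $O(r^{k-1})$. Their divergences and their brackets of length three are $O(r)$.
\item The $\tilde X_i$ and $[\tilde X_i,\tilde X_j]$ span $\R^n$ uniformly.
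\item If $\rho(x)\le Cr$, then $\tilde\varphi(y)=r^{-2}\varphi(x+M_{x,r}y)$ is bounded with all its derivatives. The functions $\tilde X_j\tilde\varphi$ and $\tilde X_i\tilde X_j\tilde\varphi$ are the pullbacks of $r^{-1}X_j\varphi$ and $H_{ij}$.
\end{enumerate}
The first property follows from the bounds on $M_{x,r}^{\pm1}$. For the second, pair the vector fields with the covector $M_{x,r}\xi$ and use the step two condition. For the third, note that $|M_{x,r}\nabla\varphi(x)|\le Cr^2$.

By the comparability above and Vitali's covering argument, there is for each $r$ a family $\psi_{r,\iota}$, supported in ellipsoids of scale $r$ with bounded overlap, such that $\sum_\iota\psi_{r,\iota}^2=1$ on $\overline\Omega$ and $|X\psi_{r,\iota}|\le C/r$.

\paragraph{Non-characteristic points:}
\begin{prop}\label{nonchar}
Let $X_i$, $A_{ij}$ and $\varphi$ be smooth on the unit ball $B$. Suppose that \eqref{leg} holds, that the vector fields have step two at $0$, and that $X\varphi(0)\ne0$. There are $\varepsilon,C>0$ with the following property. If $v$ belongs to the space $V$ of $B\cap\{\varphi>0\}$, is supported in $\varepsilon B$, and satisfies $Lv\in L^2$, then $v\in H^1_0$ and
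\begin{equation}\label{ncest}
\norm{XXv}+\norm{\nabla v}\le C(\norm{Lv}+\norm{Xv}+\norm v).
\end{equation}
The constants depend only on the dimensions, on lower bounds in the three hypotheses, and on bounds for the data and their derivatives.
\end{prop}
\begin{proof}
Suppose first that $v$ is smooth up to $\{\varphi=0\}$, where it vanishes. We make an invertible change of the frame $(X_i)$ and choose coordinates $(y,t)$ with $t=\varphi$, so that $X_1=\partial_t$ and $X_it=0$ for $i\ge2$. This preserves the hypotheses. Write $\norm v_1=\norm{Xv}+\norm v$.

Let $\Lambda=(1-\Delta_y)^{1/2}$ and $P=\chi\Lambda^{1/2}\chi$, where $\chi$ is a real cutoff equal to $1$ near the support of $v$. The commutators $[X_i,P]$ and $[A_{ij},P]$ are tangential operators of order $1/2$ and $-1/2$. By \eqref{sub}, applied to the extensions of $v$ and $Pv$ by zero,
\[
|q(Pv,Pv)-q(v,P^2v)|\le C\norm v_1\norm{Pv}_1,\qquad|q(v,P^2v)|\le\norm{Lv}\norm{P^2v}\le C\norm{Lv}\norm{Pv}_1 .
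\]
So $\norm{Pv}_1\le C(\norm{Lv}+\norm v_1)$. By \eqref{sub} again, $\norm{\Lambda v}$ obeys the same bound. Since $\partial_t=X_1$, so does $\norm v_{H^1}$.

Now let $W=X_l$ with $l\ge2$. The functions $Wv$ and $W^*Wv$ vanish on $\{t=0\}$. We compare $q(Wv,Wv)$ with $q(v,W^*Wv)=\langle W^*Wv,Lv\rangle$. The only error term which needs care is $\langle[W^*,X_i]Wv,A_{ij}X_jv\rangle$. There we commute $W$ to the left and integrate it by parts, which produces no boundary term. We obtain
\[
|q(Wv,Wv)-q(v,W^*Wv)|\le C\norm v_{H^1}(\norm{XWv}+\norm v_{H^1}).
\]
This bounds $X_iWv$, and hence $WX_iv$. Finally, the equation bounds $X_1^2v$, because $A_{11}$ is invertible.

For general $v$, we use elliptic regularization. The operator $L-\sigma\Delta$, $0<\sigma\le1$, is associated with the vector fields $X_i$ and $\sqrt\sigma\,\partial_k$. They satisfy the hypotheses uniformly in $\sigma$. Choose a smooth subdomain of $B\cap\{\varphi>0\}$ which coincides with it near the support of $v$. On this subdomain, solve the Dirichlet problem $(L+1-\sigma\Delta)v_\sigma=g_\sigma$, where $g_\sigma$ is smooth and tends to $(L+1)v$ in $L^2$. The $v_\sigma$ are smooth up to the boundary, have bounded energy, and tend weakly to $v$. Apply \eqref{ncest} to $\chi v_\sigma$ and let $\sigma\to0$.
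\end{proof}

The estimate also holds at interior points. Indeed, the step two condition bounds $\max_i|X_i(0)|$ from below, so we can take for $\varphi$ an affine function which is positive on $\varepsilon B$.

\paragraph{Weighted estimates:}
\begin{prop}\label{transfer}
Under the hypothesis of Theorem \ref{weighted}, the operator $L_\theta:V\to V'$ is invertible for all $\theta\in[0,\theta_0]$.
\end{prop}
\begin{proof}
Let $x_0\in\Sigma$. We first show that $L_\theta$ is bounded below on the functions supported in some neighbourhood of $x_0$. If not, then by \eqref{garding} there are non-zero $u_k\in C_c^\infty(\Omega)$, whose supports shrink to $x_0$, with $\norm{L_\theta u_k}_{V'}=o(\norm{u_k/\rho})$.

Fix $R\ge1$ and take $\chi$ as in Lemma \ref{limit}. For $k$ large, apply Proposition \ref{loc} to the functions
\[
\chi(R^{-1}\log\rho-j)\,\psi_{s_j,\iota},\qquad s_j=Re^{R(j+1)}\le1 .
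\]
We obtain $v_k\neq 0$ with $\norm{L_\theta v_k}_{V'}\le CR^{-1}\norm{v_k/\rho}$. It is supported in an ellipsoid of some scale $r_k\to0$, and in the set $\{e^{-2R}/R\le\rho/r_k\le1/R\}$.

We rescale with $M_{x_k,r_k}$, where $x_k\in\operatorname{supp}v_k$. Along a subsequence, the $\tilde X_i$ converge in $C^\infty$ to affine vector fields $\hat X_i$ on $\R^n$. These are divergence free and of step two, and their brackets of length three vanish. The $\tilde\varphi$ converge to a function $\hat\varphi$ with $\hat X_i\hat X_j\hat\varphi=H_{ij}(x_0)$, and the coefficients converge to $A(x_0)$. The flows of the $\hat X_i$, together with $t=\hat\varphi$ and $a_j=\hat X_j\hat\varphi$, define a model on $L^2(\R^n)$ for the matrix $H(x_0)$.

In this model, $C_c^\infty(\{\hat\varphi>0\})$ is dense in $V$. Indeed, the elements of $\cD$ are smooth functions, and they can be cut off at infinity because the $\hat X_i$ grow at most linearly.

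Normalize the rescaled $v_k$ by $\norm{v_k/\rho}=1$. They are supported in a fixed ball. By \eqref{garding} and \eqref{sub}, a subsequence converges in $L^2$ to a function $v$ with $\norm{v/\rho}=1$, $\hat Xv\in L^2$, and compact support in $\{\hat\varphi\ge0\}$. By Proposition \ref{member}, $v\in V$. Each $\psi\in C_c^\infty(\{\hat\varphi>0\})$ is a test function on the rescaled domain for $k$ large. Passing to the limit in $q_\theta(v_k,\psi)$ gives $\norm{L_\theta v}_{V'}\le C/R$. For $R$ large, this contradicts Theorem \ref{abstract} and \eqref{hardy}.

Cover $\Sigma$ by finitely many of the neighbourhoods just found, and take a partition of unity on $\overline\Omega$. Away from $\Sigma$ we use \eqref{garding}. The commutators \eqref{comm} are compact, because $V\subseteq L^2$ is. So $L_\theta$ is left Fredholm for every $\theta\in[0,\theta_0]$. Its index equals that of $L_0$, which is $0$. If $L_\theta v=0$, then $\rho^\theta v\in V$ and $L_0(\rho^\theta v)=0$, so $v=0$. Hence $L_\theta$ is invertible.
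\end{proof}

\begin{proof}[Proof of Theorem \ref{weighted}]
By \eqref{hardy}, $\norm{\rho^{-\theta}f}_{V'}\le C\norm{\rho^{1-\theta}f}$. Let $v=L_\theta^{-1}(\rho^{-\theta}f)$. Then $\rho^\theta v\in V$ solves the Dirichlet problem, so it equals $u$. This gives
\begin{equation}\label{low}
\norm{\rho^{-\theta}Xu}+\norm{\rho^{-1-\theta}u}\le C\norm{\rho^{1-\theta}f}.
\end{equation}

We can suppose that $\rho\le1$, by multiplying $\varphi$ by a constant. Let $x\in\overline\Omega\setminus\Sigma$, and rescale at $x$ with $r=\rho(x)$. Then $\tilde\varphi(0)+|\tilde X\tilde\varphi(0)|^2=1$. So on a ball $\varepsilon B$ of fixed radius, $\rho$ is comparable to $r$, and either $\tilde\varphi>0$ or $|\tilde X\tilde\varphi|\ge1/2$. Let $E_x$ be the image of $\varepsilon B$, and $E_x'$ that of $\frac\varepsilon2B$. We apply Proposition \ref{nonchar} to $u$ multiplied by a cutoff, and obtain
\[
\norm{XXu}_{L^2(E_x'\cap\Omega)}\le C\big\|\,|f|+\rho^{-1}|Xu|+\rho^{-2}|u|\,\big\|_{L^2(E_x\cap\Omega)}.
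\]
Two sets $E_x$ which meet in $\overline\Omega$ have comparable matrices. By Vitali's argument, we can cover $\Omega$ by sets $E_x'$ so that the $E_x$ have bounded overlap. Multiply the last inequality by $\rho(x)^{1-\theta}$, sum the squares, and use \eqref{low}.
\end{proof}

\paragraph{Hermitian operators:}
\begin{prop}\label{herm}
If $A_{ij}^*=A_{ji}$, then no $\theta\in(0,1]$ is critical.
\end{prop}
\begin{proof}
We work on the cone. Let $u$ satisfy the three conditions of Definition \ref{crit}, and extend it by zero to $Y$. The only characteristic point of $\{t=0\}$ is the origin, so $u\in H^1_{\mathrm{loc}}(Y\setminus\{0\})$ by Proposition \ref{nonchar}.

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $U=\chi(\rho/R)u$ with $R\ge2$. The integral of $|\bX u|^2+|u/\rho|^2$ over $\{r\le\rho\le2r\}$ is a constant times $r^{2\theta}$. Since $\theta>0$, it follows that $U\in V$. The function $f=L_0U$ is supported in $\{R\le\rho\le2R\}$. By homogeneity,
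\[
\norm f\le CR^{\theta-1},\qquad\norm{\partial_tU}_{L^2(\rho\ge R/2)}\le CR^{\theta-1}.
\]

Let $U^\flat(t,a)=U(t-1,a)$. It belongs to $V$, and $q(U^\flat,U^\flat)=q(U,U)$ because $\partial_t$ commutes with the $\bX_i$. As $q$ is Hermitian,
\[
q(U-U^\flat,U-U^\flat)=2\Re\,q(U,U-U^\flat)=2\Re\langle U-U^\flat,f\rangle\le CR^{2\theta-2}.
\]
On the strip $\{0<t<1\}$, the function $U^\flat$ vanishes. Therefore
\[
\int_{0<t<1,\ \rho<R}|\bX u|^2\le CR^{2\theta-2}.
\]
If $\theta<1$, we let $R\to\infty$. Then $\bX u=0$ on the strip, hence everywhere by homogeneity, and $u=0$.

If $\theta=1$, then $|\bX u|^2$ is integrable on the strip. So its integral over the part where $2^j<|a|<2^{j+1}$ tends to $0$ as $j\to\infty$. By homogeneity, this says that
\begin{equation}\label{flat}
\frac1h\int_{0<t<h,\ 1<|a|<2}|\bX u|^2\longrightarrow0,\qquad h=4^{-j}.
\end{equation}
Let $\psi\in C_c^\infty(\{1<|a|<2\})$, and let $\gamma$ be smooth, zero on $(-\infty,1/2]$ and equal to $1$ on $[1,\infty)$. Then $q(u,\gamma(t/h)\psi)=0$. By the Cauchy--Schwarz inequality and \eqref{flat}, the term in which $\gamma$ is differentiated tends to $0$. Hence $q(u,\psi)=0$. By homogeneity, $u$ solves $\sum\bX_iA_{ij}\bX_ju=0$ on the whole of $Y\setminus\{0\}$.

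This system has analytic coefficients. By \eqref{leg}, its principal symbol is invertible at every real covector which does not annihilate all the $\bX_i$. So by Holmgren's theorem, every exterior normal to the support of $u$ annihilates all the $\bX_i$. By Bony's theorem, a closed set with this property is invariant under the flows of the $\bX_i$. For these two theorems, see \cite{Bony} and \cite[Sections 8.5 and 8.6]{Hor}. The set $Y\setminus\{0\}$ is connected, so by Chow's theorem the support of $u$ in it is empty or everything. As $u=0$ for $t<0$, it is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{herm}, Theorem \ref{weighted} applies with $\theta=\theta_0=1$. This bounds $XXu$. The bound on $\nabla u$ follows because the $X_i$ and $[X_i,X_j]$ span $\R^n$.
\end{proof}

\begin{cor}\label{nondiv}
Let $\mathcal W=\{u\in V:XXu\in L^2\}$. Suppose that the $A_{ij}$ are merely continuous on $\overline\Omega$, and satisfy \eqref{leg} and $A_{ij}^*=A_{ji}$. Then $\sum A_{ij}X_iX_j:\mathcal W\to L^2$ is Fredholm of index $0$.
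\end{cor}
\begin{proof}
By Theorem \ref{main}, $\sum X_i^*X_i:\mathcal W\to L^2$ is an isomorphism. Since $L^2\subseteq V'$ is compact, so is $\mathcal W\subseteq V$. So terms of order at most one are compact on $\mathcal W$, and the corollary holds for constant coefficients. Freezing the coefficients on a fine partition of unity shows that the operator is left Fredholm in general. Its index does not change along the segment which joins $(A_{ij})$ to the identity.
\end{proof}

\paragraph{Step three:}
\begin{prop}\label{three}
On $\R^3$, let $X_1=\partial_x$, $X_2=\partial_y$, $X_3=y^2\partial_t$ and $L=\sum X_i^*X_i$. Let $\Omega$ be a smooth bounded domain which coincides with $\{t>-x^2\}$ near the origin. There is $u\in V$ with $Lu\in L^2$ and $XXu\notin L^2$.
\end{prop}
\begin{proof}
Otherwise, the closed graph theorem gives $\norm{XXu}\le C(\norm{Lu}+\norm u)$ whenever $u\in V$ and $Lu\in L^2$. For $\varepsilon>0$, put $r=\varepsilon^{3/2}$ and
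\[
x=r\xi,\qquad y=\varepsilon+r\eta,\qquad t=r\varepsilon^2\sigma .
\]
The vector fields $rX_i$ become $\partial_\xi$, $\partial_\eta$ and $(1+\varepsilon^{1/2}\eta)^2\partial_\sigma$. On any bounded set, the domain becomes $\{\sigma>-\varepsilon^{-1/2}\xi^2\}$ for small $\varepsilon$. So it avoids the half-plane $S=\{\xi=0,\ \sigma\le0\}$, and it eventually contains each compact subset of $D=\R^3\setminus S$.

Let $w=\chi_1(\eta)\chi_2(\xi,\sigma)\Re\sqrt{\sigma+i\xi}$, where $\chi_1,\chi_2$ are cutoffs equal to $1$ near $0$. Then $w\in H^1_0(D)$ and $g=(1-\Delta)w\in L^2(D)$, but $\nabla^2w\notin L^2(D)$.

Let $u_\varepsilon$ solve the Dirichlet problem $(1+r^2L)u_\varepsilon=g$ on the rescaled domain. The energies of the $u_\varepsilon$ are bounded. Any weak limit belongs to $H^1(\R^3)$, vanishes on $S$, and solves $(1-\Delta)u=g$ on $D$. So it equals $w$. The assumed estimate bounds the rescaled second derivatives of $u_\varepsilon$ in $L^2$, uniformly in $\varepsilon$. Hence $\nabla^2w\in L^2(D)$, a contradiction.
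\end{proof}

\begin{rem}
Invertibility is an open condition, so Proposition \ref{transfer}, and with it Theorem \ref{weighted}, extends to weights slightly larger than $\theta_0$. For Hermitian operators this gives an estimate with some $\theta>1$, which depends on the domain.

No such gain is uniform in the domain. On the paraboloids $\{t>M|z|^2\}$ of the first Heisenberg group, Jerison \cite{Jer2} found positive harmonic functions which vanish on the boundary and are homogeneous of degree $s>0$, with $s\to0$ as $M\to-\infty$. They give the critical weight $1+s$. Their second horizontal derivatives are not in $L^p$ near the origin if $p\ge4/(2-s)$. So the analogue of Theorem \ref{main} in $L^p$ is false for every $p>2$. We have not treated the case $1<p<2$.
\end{rem}

\begin{thebibliography}{KMR01}
\bibitem[AT25]{AT} F. Abedin and G. Tralli. Boundary regularity for subelliptic equations in the Heisenberg group. arXiv:2506.05151.
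\bibitem[Bon69]{Bony} J.-M. Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier} 19 (1969).
\bibitem[BT15]{BT} M. Bramanti and M. Toschi. The sharp maximal function approach to $L^p$ estimates for operators structured on H\"ormander's vector fields. arXiv:1511.03536.
\bibitem[Bro73]{Bro} I. D. Brown. Dual topology of a nilpotent Lie group. \emph{Ann. Sci. \'Ecole Norm. Sup.} 6 (1973).
\bibitem[Der71]{Der} M. Derridj. Un probl\`eme aux limites pour une classe d'op\'erateurs du second ordre hypoelliptiques. \emph{Ann. Inst. Fourier} 21 (1971).
\bibitem[Dix77]{Dix} J. Dixmier. \emph{$C^*$-algebras}. North-Holland, 1977.
\bibitem[FP83]{FP} C. Fefferman and D. H. Phong. Subelliptic eigenvalue problems. In \emph{Conference on harmonic analysis in honor of Antoni Zygmund}. Wadsworth, 1983.
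\bibitem[H\"or90]{Hor} L. H\"ormander. \emph{The analysis of linear partial differential operators I}. Second edition, Springer, 1990.
\bibitem[Jer81a]{Jer1} D. Jerison. The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, I. \emph{J. Funct. Anal.} 43 (1981), 97--142.
\bibitem[Jer81b]{Jer2} D. Jerison. The Dirichlet problem for the Kohn Laplacian on the Heisenberg group, II. \emph{J. Funct. Anal.} 43 (1981), 224--257.
\bibitem[Kat76]{Kato} T. Kato. \emph{Perturbation theory for linear operators}. Second edition, Springer, 1976.
\bibitem[Kir62]{Kir} A. A. Kirillov. Unitary representations of nilpotent Lie groups. \emph{Uspekhi Mat. Nauk} 17 (1962).
\bibitem[KN65]{KN} J. J. Kohn and L. Nirenberg. Non-coercive boundary value problems. \emph{Comm. Pure Appl. Math.} 18 (1965).
\bibitem[Kon67]{Kon} V. A. Kondrat'ev. Boundary value problems for elliptic equations in domains with conical or angular points. \emph{Trudy Moskov. Mat. Obshch.} 16 (1967).
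\bibitem[KMR01]{KMR} V. A. Kozlov, V. G. Maz'ya and J. Rossmann. \emph{Spectral problems associated with corner singularities of solutions to elliptic equations}. AMS, 2001.
\bibitem[Moh26]{Moh} O. Mohsen. Abstract maximal hypoellipticity and applications. arXiv:2601.13741.
\bibitem[RRS04]{RRS} V. Rabinovich, S. Roch and B. Silbermann. \emph{Limit operators and their applications in operator theory}. Birkh\"auser, 2004.
\bibitem[RS76]{RS} L. P. Rothschild and E. M. Stein. Hypoelliptic differential operators and nilpotent groups. \emph{Acta Math.} 137 (1976).
\bibitem[Sav98]{Sav} G. Savar\'e. Regularity results for elliptic equations in Lipschitz domains. \emph{J. Funct. Anal.} 152 (1998).
\bibitem[Str25]{St1} B. Street. Function spaces and trace theorems for maximally subelliptic boundary value problems. arXiv:2510.12775.
\bibitem[Str26a]{St2} B. Street. A priori estimates for maximally subelliptic quadratic forms. arXiv:2602.02441.
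\bibitem[Str26b]{St3} B. Street. Higher-order Gaussian bounds for maximally subelliptic boundary value problems. arXiv:2609.00245.
\end{thebibliography}
\end{document}
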